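\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,epigraph,hyperref}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}{Question}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bM}{\mathbf{M}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{On the prime factors of $\lfloor\alpha p+\beta\rfloor$, where $p$ is a prime and $\alpha$ is irrational}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\alpha>0$ be an irrational number which is not a Liouville number, and let $p\leq N$ be a random prime. We prove that, after the prime factors up to $y$ are deleted, $\lfloor\alpha p+\beta\rfloor$ is indistinguishable in total variation from a random integer if and only if $\log y/\log\log N\to\infty$. We also show that $\mu(\lfloor\alpha p+\beta\rfloor)$ has mean zero. For every irrational $\alpha>0$ we obtain infinitely many primes $p$ such that $\lfloor\alpha p+\beta\rfloor$ is a prime times a factor of size at most $(\log p)^{C}$.
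\end{abstract}
\tableofcontents

\section{Introduction}

\epigraph{\textit{``Let $\alpha>0$ be an irrational number and $\beta$ be a real number. Then there exist infinitely many primes $p$ such that $\lfloor\alpha p+\beta\rfloor$ is also prime.''}}{A conjecture of H. Li and H. Pan}

This conjecture \cite{LP} is the twin prime problem for an irrational slope. It belongs to a line of thought that starts with Watson \cite{Wat}, who proved that $n$ and $\lfloor\alpha n\rfloor$ are coprime with probability $6/\pi^2$, and with Erd\H{o}s and Lorentz \cite{EL}, who expected the same of $n$ and $\lfloor f(n)\rfloor$ whenever $f$ ignores the arithmetic of $n$. Bergelson and Richter \cite{BR} confirmed that expectation for a wide class of functions from Hardy fields.

Outside a set of small density, coprimality is decided by the small primes. Much less is known about properties which involve all prime factors. For the Liouville function $\lambda$, Crn\v{c}evi\'c, Hern\'andez, Rizk, Sereesuchart and Tao \cite{CHRST} showed that $\lambda(n)\lambda(\lfloor\alpha n\rfloor)$ has logarithmic mean zero (see also \cite{TW}). Along the primes, the conjecture above holds for almost every $\alpha$ \cite{LP}, but the results for an individual $\alpha$ come from sieves. Thus $\lfloor\alpha p+\beta\rfloor$ infinitely often has at most four prime factors (Vaughan \cite{Vau}), indeed at most three (Harman \cite{Har}), and power-free values have been studied in \cite{Akb,Dim}. Such methods do not detect the parity of the number of prime factors.

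In this paper we determine the joint distribution of all prime factors of $\lfloor\alpha p+\beta\rfloor$, apart from the very smallest.

For $m\in\N$, let $m_{>y}$ be the largest divisor of $m$ with no prime factor $\leq y$, and let $\Omega(m)$ count prime factors with multiplicity. We write $\|x\|$ for the distance from $x$ to $\Z$, and ignore the finitely many $n$ with $\lfloor\alpha n+\beta\rfloor\leq0$. For an irrational $\alpha>0$ and a function $y=y(N)\geq2$ we shall use two conditions:
\begin{itemize}
\item[(A)] there is $C>0$ such that $\|q\alpha\|\geq q^{-C}$ for all large $q\in\N$;
\item[(B)] $\log y/\log\log N\to\infty$ as $N\to\infty$.
\end{itemize}
Condition (A) says that $\alpha$ is not a Liouville number. It holds for algebraic irrationals, for $e$ and for $\pi$.

\begin{Theorem}\label{thm:A}
Let $\alpha$ satisfy {\rm(A)} and let $\beta\in\R$. Then
\[
\sup_{\mathcal A\subset\N}\left|\frac{|\{p\leq N:\lfloor\alpha p+\beta\rfloor_{>y}\in\mathcal A\}|}{\pi(N)}-\frac{|\{m\leq\alpha N:m_{>y}\in\mathcal A\}|}{\alpha N}\right|
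\]
tends to $0$ as $N\to\infty$ if and only if $y$ satisfies {\rm(B)}.
\end{Theorem}

For example, the large prime factors of $\lfloor\alpha p+\beta\rfloor$ obey the Poisson--Dirichlet law, and the proportion of $p$ for which all of them are at most $p^{1/u}$ is the value at $u$ of Dickman's function.

The sufficiency of (B) is a case of the next result, which also keeps track of the small primes.

\begin{Theorem}\label{thm:B}
Assume {\rm(A)} and {\rm(B)} and let $\beta\in\R$. Uniformly over all functions
\[
F(m)=g(m)\,\Phi\big(m_{>y},\Omega(m)\big),
\]
where $g$ is multiplicative, $\Phi$ is arbitrary and $|g|,|\Phi|\leq1$, we have
\begin{align}
\frac1{\pi(N)}\sum_{p\leq N}F(\lfloor\alpha p+\beta\rfloor)&=\frac1{\alpha N}\sum_{m\leq\alpha N}F(m)+o(1),\label{eq:B1}\\
\frac1N\sum_{n\leq N}\lambda(n)F(\lfloor\alpha n+\beta\rfloor)&=o(1).\label{eq:B2}
\end{align}
\end{Theorem}

In particular,
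\[
\sum_{p\leq N}\mu(\lfloor\alpha p+\beta\rfloor)=o(\pi(N))\qquad\text{and}\qquad\sum_{n\leq N}\lambda(n)\lambda(\lfloor\alpha n+\beta\rfloor)=o(N).
\]
The second estimate removes the logarithmic weight from \cite{CHRST} under (A). By \eqref{eq:B1}, the numbers $\Omega(\lfloor\alpha p+\beta\rfloor)$ are also equidistributed in residue classes, and may replace $\Omega(n)$ in the ergodic theorem of \cite{BR2}.

Without (A), our proof gives Theorem~\ref{thm:B} along an infinite sequence of $N$ which depends only on $\alpha$. Such a sequence is enough for the following approximation to the conjecture of Li and Pan. The conjecture itself remains open.

\begin{Theorem}\label{thm:C}
There is an absolute constant $C$ with the following property. For every irrational $\alpha>0$ and every $\beta\in\R$ there are infinitely many $N$ such that at least $N/\log^2N$ primes $p\leq N$ satisfy
\[
\lfloor\alpha p+\beta\rfloor=bq,\qquad q\text{ prime},\quad 1\leq b\leq(\log N)^C.
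\]
Under {\rm(A)} this holds for all large $N$.
\end{Theorem}

The closest earlier work concerns shifted primes. OpenAI \cite{PD} recently proved the Poisson--Dirichlet law for $p-1$, and L\"u, Wang and Wu \cite{LWW} obtained cancellation in $\sum\mu(p+2)$. See \cite{Lic,SP} for further developments and \cite[Section 2]{Lic} for an account of the method. We use none of these theorems, but we borrow from \cite{PD} the graph on primitive vectors labelled by long lists of primes, and its study through a high moment, in the tradition of \cite{HR,Pil}.

For shifted primes, the weight of an edge of that graph is a function of its labels and of a determinant. For an irrational slope it depends on $\alpha$ times a quadratic expression in the vertices, and we turn this dependence into the source of cancellation. In a suitable model, one can exchange the true edges belonging to a single prime with randomly resampled ones and leave all other edges unchanged. The classical device of symmetrization then bounds the moment. To compare the model with the integers we use a theorem on limited independence; to our knowledge, that idea entered the subject in \cite{TP}. Our treatment of Dirichlet polynomials follows Matom\"aki and Radziwi\l\l\ \cite{MR}.

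Sections~\ref{sec:disc} and~\ref{sec:ind} supply the facts we need about discrepancy and limited independence. Section~\ref{sec:graph} contains the symmetrization argument. In Section~\ref{sec:ms} we derive mean square estimates for bilinear and linear sequences, and in Section~\ref{sec:proofs} we deduce the three theorems. Section~\ref{sec:open} lists some open problems.

\section{Discrepancy estimates}\label{sec:disc}

Fix an irrational $\alpha>0$ and $\beta\in\R$, and put
\begin{gather*}
m(n)=\lfloor\alpha n+\beta\rfloor,\qquad L=\log N,\\
z=\exp(L^{3/4}),\qquad Y=\exp(L^{1/2}),\qquad G=\exp(L^{0.46}).
\end{gather*}
We call $N$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\|q\alpha\|\geq\exp(-L^{2/3})\qquad\text{for all }1\leq q\leq Y.
\end{equation}
Under (A), every large $N$ is admissible. For any irrational $\alpha$ there are infinitely many admissible $N$: take a large denominator $q_j$ of a convergent and choose $N$ with $q_j/2\leq Y<q_j$, so that $\|q\alpha\|\geq1/(2q_j)$ for $q\leq Y$.

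From now on $N$ is large and admissible. A quantity is \emph{polylogarithmic} if it is at most a fixed power of $L$, and \emph{negligible} if it is $O_B(L^{-B})$ for every $B$. Implied constants may depend on $\alpha$, $\beta$ and all fixed parameters, including these fixed powers.

\begin{Lemma}\label{lem:equi}
Let $\theta$ be $\alpha$ or $1/\alpha$ times a positive rational number of polylogarithmic height. Then $(\theta n)$ has negligible discrepancy modulo $1$ as $n$ runs over any $z$ or more consecutive integers. The same is true as $n$ runs over the primes up to $N$.
\end{Lemma}

\begin{proof}
By \eqref{eq:adm} and the inequality $|q/\alpha-r|\geq\|r\alpha\|/\alpha$ for $q,r\in\N$, we have $\|h\theta\|\geq z^{-1/2}$ for all polylogarithmic $h\geq1$. The Erd\H{o}s--Tur\'an inequality gives the first claim.

For the second, choose a reduced fraction with $|h\theta-a/q|\leq1/(q\sqrt N)$ and $q\leq\sqrt N$. By the above, $q$ exceeds every fixed power of $L$. Vinogradov's estimate \cite[Theorem 13.6]{IK},
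\[
\sum_{n\leq x}\Lambda(n)e^{2\pi ih\theta n}\ll\big(Nq^{-1/2}+N^{4/5}+(Nq)^{1/2}\big)L^3\qquad(x\leq N),
\]
and partial summation allow us to apply the Erd\H{o}s--Tur\'an inequality again.
\end{proof}

Call $(v,v')\in\N^2$ \emph{bad} if $\|\alpha f(v,v')\|<z^{-1/2}$ for some non-zero linear or quadratic form $f$ with integer coefficients of modulus at most $G$.

\begin{Lemma}\label{lem:bad}
For $X\geq Y^{1/4}$ there are $O(X^2Y^{-1/5})$ bad pairs in $[1,X]^2$.
\end{Lemma}

\begin{proof}
Fix $f$ and choose $\mathbf d\in\{(1,0),(0,1),(1,1)\}$ with $f(\mathbf d)\neq0$. On a lattice line with direction $\mathbf d$, the form is an integer polynomial $P(j)$ with leading coefficient $f(\mathbf d)$. Suppose that $\|\alpha P(j)\|<z^{-1/2}$ at three points $j_1<j_2<j_3\leq j_1+Y^{1/4}$. In the linear case put $q=P(j_2)-P(j_1)$, and in the quadratic case put
\begin{align*}
q&=(j_3-j_2)P(j_1)-(j_3-j_1)P(j_2)+(j_2-j_1)P(j_3)\\
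&=f(\mathbf d)(j_2-j_1)(j_3-j_1)(j_3-j_2).
\end{align*}
Then $0<|q|\leq Y$ and $\|q\alpha\|\leq3Y^{1/4}z^{-1/2}$, contrary to \eqref{eq:adm}. So each of the $O(G^3)$ forms accounts for $O(X^2Y^{-1/4})$ pairs.
\end{proof}

\section{Limited independence}\label{sec:ind}

We need two known results about a random element of $\{0,1\}^n$. It is called \emph{$t$-wise independent} if any $t$ of its coordinates are jointly uniform.

\begin{Theorem}[Bazzi \cite{Baz}; see also \cite{Raz}]\label{thm:Bazzi}
There is an absolute constant $C$ such that, for $0<\epsilon<1/2$ and $t\geq C\log^2(r/\epsilon)$, the probability of any conjunction of $r$ clauses (disjunctions of coordinates and their negations) under a $t$-wise independent law is within $\epsilon$ of its probability under the uniform law.
\end{Theorem}

\begin{Theorem}[Alon, Goldreich and Mansour \cite{AGM}]\label{thm:AGM}
If the law of any $t$ coordinates is within $\epsilon$ of uniform in total variation, then the whole law is within $O(n^t\epsilon)$ of a $t$-wise independent law.
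\end{Theorem}

\begin{Lemma}\label{lem:fool}
Let $M$ be large. Let $Z_1,\dots,Z_n$, $n\leq M$, be random variables with values in sets of size at most $M$. Suppose that the joint law of any $(\log M)^5$ or fewer of them is within $\exp(-(\log M)^7)$ of uniform. Let $\mathcal F$ be an intersection of at most $M$ events, each depending on at most $\log M$ of the variables. Then the probability of $\mathcal F$ is within $O(1/M)$ of its probability for independent uniform variables.
\end{Lemma}

\begin{proof}
Let $Z_i$ take values in $\{0,\dots,n_i-1\}$. Encode it by the first $r=\lceil5\log M\rceil$ binary digits of $(Z_i+U_i)/n_i$, where the $U_i$ are independent and uniform in $[0,1)$. Independent uniform $Z_i$ give independent uniform digits. For any law, a fixed decoding recovers $Z_i$ unless $U_i<n_i2^{-r}$, so all variables are decoded correctly with probability $1-O(1/M)$.

In terms of the digits, $\mathcal F$ is a conjunction of $\exp(O(\log^2M))$ clauses. Apply Theorems~\ref{thm:AGM} and~\ref{thm:Bazzi} with $t=\lfloor(\log M)^5\rfloor$.
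\end{proof}

\section{Removing one prime from a multiplier}\label{sec:graph}

Fix $k,E\geq1$. Let $C_0,\dots,C_k\geq L^E$ be polylogarithmic and such that the intervals $[C_i,2C_i)$ are disjoint. Let $\cQ_i$ be the set of primes in $[C_i,2C_i)$. We call
\[
\cB=\{q_0q_1\cdots q_k:q_i\in\cQ_i\}
\]
a \emph{$(k,E)$-family}. Its elements have order $R:=C_0\cdots C_k$. For $m\geq1$ let $\nu(m)$ be the number of $b\in\cB$ dividing $m$, and put $\nu(m)=0$ otherwise. Since $\sum_{q\in\cQ_i}1/q\ll1$, for each fixed $r$ we have
\begin{equation}\label{eq:lcm}
\sum_{b_1,\dots,b_r\in\cB}\frac1{[b_1,\dots,b_r]}\ll1,\qquad\text{and hence}\qquad\sum_{m\leq X}\nu(m)^r\ll X.
\end{equation}

Let $\gamma$ be completely multiplicative with $|\gamma|\leq1$. All estimates are uniform in $\gamma$. For a finitely supported sequence $a$ define
\[
a^\sharp(x)=\sum_{0\leq\alpha n+\beta-x<1}a(n)\quad(x\in\R),\qquad Ta(w)=\sum_{b\in\cB}\gamma(b)a^\sharp(bw)\quad(w\in\N).
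\]
Clearly
\begin{equation}\label{eq:triv}
\|Ta\|_1\leq\sum_n|a(n)|\,\nu(m(n)).
\end{equation}
If $a$ is supported in $[\sqrt N,4N]$, then
\begin{equation}\label{eq:square}
\|Ta\|_2^2=\sum_{b,b',n,n'}a(n)\overline{a(n')}\,\omega\,1_{b\mid m(n)},
\end{equation}
where $\omega=\gamma(b)\overline{\gamma(b')}\,1_{[0,1)}(\alpha n'+\beta-b'm(n)/b)$. In terms of $t:=b'n-bn'$,
\begin{equation}\label{eq:omega}
\omega=\gamma(b)\overline{\gamma(b')}\,1_{[0,1)}\Big(\frac{b'}b\big(\alpha n-m(n)\big)+\beta-\frac{\alpha t}b\Big).
\end{equation}
Thus $\omega\neq0$ implies $|t|\leq\kappa R$ for a constant $\kappa$.

In this section and the next we write $b=pc$ and $b'=p'c'$ with $p,p'\in\cQ_0$. Let $\mathcal S(a)$ be the sum obtained from \eqref{eq:square} on replacing $1_{b\mid m(n)}$ by $p^{-1}1_{c\mid m(n)}$.

We call $a$ \emph{bilinear} if it is a Dirichlet convolution $a_1*a_2$, where $|a_1|,|a_2|\leq1$, the sequence $a_1$ is supported in $[U,2U]$, the sequence $a_2$ is supported on the primes in $[V,2V]$, and
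\[
z\leq V\leq\sqrt N/z,\qquad N/z\leq UV\leq N.
\]
These conditions imply $U/V\geq z$, $U\geq\sqrt N$ and $|a|\ll L$. The main result of the section is the following.

\begin{Proposition}\label{prop:core}
Let $A\geq1$, $k=\lceil1400A\rceil$ and $E\geq k$. For every bilinear $a$,
\[
\|Ta\|_2^2=\mathcal S(a)+O(NRL^{-A}).
\]
\end{Proposition}

The proof needs three lemmas. The first holds for all $k$ and $E$.

\begin{Lemma}\label{lem:deg}
Give $(b,b',n,n')$ the weight $1_{b\mid m(n)}+p^{-1}1_{c\mid m(n)}$. The quadruples with $\sqrt N\leq n\leq4N$, $|t|\leq\kappa R$ and $\gcd(t,bb')>1$ have total weight $O(NRL^{-E})$.
\end{Lemma}

\begin{proof}
There are $O(R^2L^{-E})$ pairs with $\gcd(b,b')>1$, and each contributes $O(N/R)$. For each coprime pair there are $O(RL^{-E})$ relevant values of $t$. Each of these confines $n$ to one class modulo $b$ and determines $n'$ from $n$, so it contributes $O(N/R^2)$ by Lemma~\ref{lem:equi}.
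\end{proof}

Since $|a|\ll L$, we may restrict both sums in Proposition~\ref{prop:core} to $\gcd(t,bb')=1$. Then $\gcd(b,b')=1$, and so $p\neq p'$. By averaging over all partitions $\cQ_0=\cP\cup\cP'$, we may further restrict to $p\in\cP$ and $p'\in\cP'$ for one such partition. Let $\Sigma$ be the difference of the two restricted sums. Put
\begin{gather*}
K=L^A,\qquad J=\lfloor L^{0.01}\rfloor,\qquad\Delta=J^k,\qquad\ell=2\lceil L^{0.02}\rceil,\\
W=\exp(L^{0.02}),\qquad M=\exp(L^{0.05}).
\end{gather*}
Then $K^{13}\leq\Delta\leq C_0$. We have to show that $\Sigma\ll NR/K$.

\paragraph{The graph.}
A \emph{label} consists of one prime from $\cQ_0$ and, for each $1\leq i\leq k$, an ordered list of $J$ distinct primes from $\cQ_i$. Let $S$ denote the product of all these primes, so that $S=W^{o(1)}$. A \emph{node} is a label together with a point $P=(x,v)\in\Z^2$, where $v\in[V,2V]$ is prime and $v\nmid x$. It is a \emph{source} if its prime from $\cQ_0$ lies in $\cP'$, and a \emph{target} otherwise. It is a \emph{vertex} if $S\mid x$, and in that case we write $x=Su$.

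A source with data $P=(x,v)$, $S$ and a target with data $P'=(x',v')$, $S'$ are joined by a \emph{link} if two conditions hold. First, each of their $k$ lists differs in exactly one position. Thus $S=Db'$ and $S'=Db$ with coprime $b,b'\in\cB$, and $Dbb'$ is squarefree. Second,
\[
\det(P,P')=xv'-x'v=Dt,\qquad t\in\Z,\quad|t|\leq\kappa R,\quad\gcd(t,bb')=1.
\]
An \emph{edge} is a link between two vertices. For a link $e$, let $p_e\in\cP$ be the prime with $b=p_ec$, and put
\[
\theta_e=\alpha xv'/S,\qquad m_e=\lfloor\theta_e+\beta\rfloor.
\]
Define $\omega_e$ by \eqref{eq:omega}, with $\theta_e-m_e$ in place of $\alpha n-m(n)$.

Given $P$, the value of $\det(P,P')$ determines $v'$ modulo $v$, and so leaves $O(1)$ choices for $P'$. Also, the slope $x/v$ changes by at most $W^{o(1)}/V^2$ along a link. Call a node \emph{near} a given node if it is at most $2\ell+1$ links away. It follows that at most $W$ nodes are near a given one, that they span at most $W$ links, and that their points have determinant at most $W$ in modulus with the given point.

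For $p\in\cP$ let $\xi_p^0=0$, and let $\xi_p^1,\xi_p^2$ be uniformly random symmetric bilinear forms on $\mathbb F_p^2$, all independent. For $i=0,1,2$ let $X_e^i$ be the indicator of the event that
\begin{equation}\label{eq:X}
e\text{ is an edge},\qquad c\mid m_e,\qquad Sm_e+\xi^i_{p_e}(P,P')\equiv0\pmod{p_e}.
\end{equation}
Put $X_e=X_e^0+X_e^1+X_e^2$. For an edge we have $X^0_e=1_{b\mid m_e}$ and $\Ex X_e^2=p_e^{-1}1_{c\mid m_e}$.

On vertices define $f(o)=a_1(u)\overline{a_2(v)}$, and on other nodes put $f=0$. For a target $o$ let
\[
\Psi^i(o)=\sum_{e\ni o}f(s_e)\,\omega_eX_e^i,
\]
where $s_e$ is the source of $e$.

Expand the convolutions in $\Sigma$ by writing $n=uv'$ and $n'=u'v$. As $0<|t|<V$, we have $v\nmid u$ and $v'\nmid u'$. Each term of $\Sigma$ therefore corresponds to exactly $\Delta\Pi$ edges between points $(Db'u,v)$ and $(Dbu',v')$. Here $\Delta$ counts the choices of positions, and
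\[
\Pi=\prod_{i=1}^k(|\cQ_i|-2)(|\cQ_i|-3)\cdots(|\cQ_i|-J)
\]
counts the ways of filling the other positions. Hence
\begin{equation}\label{eq:red}
\Delta\Pi\,|\Sigma|=\Big|\Ex\sum_o\overline{f(o)}\big(\Psi^0(o)-\Psi^2(o)\big)\Big|\leq\Ex\|\Psi^0-\Psi^2\|_1.
\end{equation}

Let $H=\lceil2^{k+3}U/V\rceil$, and let $\cV$ be the set of vertices with $0<u<Hv$. It contains the support of $f$ and every vertex joined to that support. There are $O(\Pi R)$ labels, so $|\cV|\ll N_*:=\Pi RN$.

\paragraph{The model.}
A \emph{seed} is a vertex with $0<u<v$. Fix a seed, with point $P_0=(x_0,v_0)$ and label product $S_0$. The shears $(x,v)\mapsto(x+S_0hv,v)$, $h\in\Z$, preserve nodes and links. The images of the seeds for $0\leq h<H$ make up $\cV$.

The configuration around the $h$-th image can be described on the nodes near the seed, by declaring that
\begin{equation}\label{eq:model}
\text{a node is a vertex if }S\mid x+S_0hv,\qquad\theta_e=\frac{\alpha xv'+\Theta(P,P')}S,
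\end{equation}
where $\Theta$ is the symmetric bilinear form $\Theta(P,P')=\alpha S_0h\,vv'$. The law of the forms $\xi^i_p$ is unaffected by a shear.

Complete $P_0$ to a basis of $\Z^2$ by $P_1=(x_1,v_1)$ with $\det(P_0,P_1)=1$ and $0<v_1<v_0$. In this basis $\Theta$ has the three entries
\begin{equation}\label{eq:entries}
\alpha S_0h\,(v_0^2,\ v_0v_1,\ v_1^2).
\end{equation}
Let $Q$ be the product of all primes in $\cQ_0\cup\dots\cup\cQ_k$. The quantities $X^i_e$ and $\omega_e$ depend on $h$ and $\Theta$ only modulo $Q$. The \emph{model} at our seed is defined by \eqref{eq:model}, but with $h$ uniform in $\Z/Q\Z$ and the three entries of $\Theta$ uniform in $\R/Q\Z$, independently of each other and of the $\xi_p^i$.

A \emph{monomial} at a node is a product of a constant of modulus at most $1$, at most $4\ell$ factors of the form $X_e^i$, $\omega_e$ or $\overline{\omega_e}$, and one factor $\exp(-\sum c_{e,i}X_e^i)$ with constants $c_{e,i}\geq0$. Only links between nodes near the given one may occur.

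\begin{Lemma}\label{lem:transfer}
Attach to each seed $o$ a sum $\Xi_o$ of at most $M^{1/10}$ monomials, and transport it by the shears to the $H$ images of $o$. Suppose that the expectation of each $\Xi_o$ in the model has modulus at most $B$, where $B\geq1$. Then $\sum_{o\in\cV}\Ex\,\Xi_o\ll BN_*$.
\end{Lemma}

\begin{proof}
For a fixed label, $(v_0,v_1)$ determines the seed. By Lemma~\ref{lem:bad}, the seeds for which this pair is bad contribute $O(N_*M^{1/10}Y^{-1/5})$. Fix any other seed, and fix the $\xi_p^i$. It suffices to show that the mean of a monomial over $0\leq h<H$ is within $O(M^{-1/4})$ of its mean in the model.

Select each pair $(e,i)$ independently with probability $1-\exp(-c_{e,i})$. The exponential factor is the probability that $X^i_e=0$ for all selected pairs. We may therefore replace the monomial by the indicator of an intersection of $O(W)$ events, each concerning a single link.

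Split the entries of $\Theta$ into integer and fractional parts, $\Theta=\Theta_{\Z}+\Theta_\infty$. For each prime $q\mid Q$ let $Z_q=(h,\Theta_\Z)\bmod q$. Divide $[0,1)^3$ into cubes of side $1/\lfloor M^{1/3}\rfloor$, and let $Z_\infty$ be the cube containing $\Theta_\infty$. In the model these variables are independent and uniform.

We check the hypothesis of Lemma~\ref{lem:fool} when $h$ is uniform in $[0,H)$. Let $Q'$ be a product of at most $(\log M)^5$ primes dividing $Q$, so that $Q'\leq\exp((\log M)^6)$. To prescribe $Z_\infty$ and the $Z_q$ with $q\mid Q'$ is to prescribe a class $h=h_0+Q'h'$ and a box for $\Theta/Q'$ in $(\R/\Z)^3$. By \eqref{eq:entries}, $\Theta/Q'$ is a translate of $h'\alpha S_0(v_0^2,v_0v_1,v_1^2)$. Apply the Erd\H{o}s--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT} with frequencies up to $G_1=\exp((\log M)^9)$. Since $S_0G_1\leq G$ and $(v_0,v_1)$ is not bad, the discrepancy is
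\[
\ll G_1^{-1}+G_1^3Q'z^{1/2}/H\ll G_1^{-1}.
\]
There are at most $MQ'^4$ prescriptions, so the hypothesis holds.

An event concerning a link $e$ depends only on $\Theta_\infty$ and on the $O(J)$ variables $Z_q$ with $q\mid Dbb'$. For fixed $Z_q$, it can change only when $\Theta_\infty(P,P')$ crosses one of three cosets of $\Z$, and these cosets do not depend on the $Z_q$. The coordinates of $P$ and $P'$ in the basis $P_0,P_1$ are $O(W)$. So all the changes take place on $O(W^3)$ planes, which meet a proportion $O(M^{-1/4})$ of the cubes. On the remaining cubes we may replace $\Theta_\infty$ by the centre of $Z_\infty$. Lemma~\ref{lem:fool} now applies.
\end{proof}

For a link $e$ at a node $o$, let $P_e$ be the point at its other end. Call two links $e_1,e_2$ at $o$, possibly equal, \emph{resonant} if $p_{e_1}=p_{e_2}$ and this prime divides $\det(P_{e_1},P_{e_2})$.

\begin{Lemma}\label{lem:pairs}
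We have
\[
\Ex\sum_{o\in\cV}\ \sum_{e_1,e_2\ni o}X_{e_1}X_{e_2}\ll\Delta^2N_*,\qquad
\Ex\sum_{o\in\cV}\ \sum_{\substack{e_1,e_2\ni o\\ \mathrm{resonant}}}X_{e_1}X_{e_2}\ll\Delta N_*.
\]
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:transfer} we may work in the model at a seed $o$. A link $e\ni o$ is specified by its positions ($\Delta$ choices), by $P_e=(x_e,v_e)$ ($O(R)$ choices), and by the product $b_e\in\cB$ of the new primes in the other label.

Since $D$ divides $x_0$ and $\det(P_0,P_e)$, it divides $x_e$. The other end is thus a vertex exactly when
\[
b_e\mid x_e/D+(S_0/D)hv_e,
\]
which singles out one class of $h$ modulo $b_e$. So $e_1$ and $e_2$ are both edges with probability at most $1/[b_{e_1},b_{e_2}]$. By \eqref{eq:lcm}, this sums to $O(1)$ over the new primes. Given $h$ and the $\xi^i_p$, the other conditions in \eqref{eq:X} prescribe $m_e$ modulo $b$.

Suppose that $P_{e_1}=P_{e_2}$. A prime in the lists of $o$ is retained by a link if and only if it divides $\det(P_0,P_e)$. So the two links have the same positions. As $m_{e_1}$ is uniform modulo $b$, such pairs contribute $O(\Delta R\cdot R^{-1})=O(\Delta)$.

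Suppose that $P_{e_1}\neq P_{e_2}$. These are primitive vectors with positive second coordinates, so they are linearly independent. Hence the pair $(\Theta(P_0,P_{e_1}),\Theta(P_0,P_{e_2}))$ is uniform on $(\R/Q\Z)^2$, and the two prescriptions hold with probability $O(R^{-2})$. Such pairs contribute $O(\Delta^2)$. This proves the first bound.

For resonant pairs, fix the common prime $p$, all the positions and $P_{e_1}$. Let $D$ be the product of the primes retained by $e_2$. Then $P_{e_2}$ lies in the lattice
\[
\{P\in\Z^2:D\mid\det(P_0,P),\ p\mid\det(P_{e_1},P)\},
\]
which has index $Dp$. The slopes of two distinct candidates for $P_{e_2}$ differ by at least $Dp/(4V^2)$, and all of them lie in an interval of length $O(DR/V^2)$. So there are only $O(R/C_0)$ candidates. Repeating the count above, resonant pairs with distinct points contribute $O(\Delta^2/C_0)=O(\Delta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
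By \eqref{eq:red} it suffices to prove that
\begin{equation}\label{eq:goal}
\Ex\|\Psi^0-\Psi^2\|_1\ll\Delta N_*/K.
\end{equation}

\emph{Step 1: damping large degrees.} Let $d(o)=\sum_{e\ni o}X_e$, and let $d_p(o)$ be the part of this sum with $p_e=p$. For a target $o$ and a link $e$ put
\[
\phi(o)=\exp\Big(-\frac{d(o)}{K\Delta}\Big),\qquad
\phi_e=\exp\Big(-\frac{d(s_e)}{K^3\Delta}-\frac{d_{p_e}(s_e)}{K^3}\Big),
\]
and define
\[
\widetilde\Psi^i(o)=\phi(o)\sum_{e\ni o}\phi_ef(s_e)\,\omega_eX_e^i.
\]
Two edges at a source with the same $p_e$ are resonant, since this prime divides the first coordinates of both targets. From Lemma~\ref{lem:pairs} and $1-\exp(-x)\leq x$ we obtain
\begin{equation}\label{eq:loss}
\Ex\sum_{s_e\in\cV}(1-\phi_e)X_e\ll\frac{\Delta N_*}{K^3},\qquad
\Ex\sum_{\text{targets }o\in\cV}(1-\phi(o))d(o)\ll\frac{\Delta N_*}K.
\end{equation}
Consequently
\begin{equation}\label{eq:L1}
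\Ex\|\Psi^i-\widetilde\Psi^i\|_1\ll\Delta N_*/K.
\end{equation}

\emph{Step 2: comparing the two random copies.} Let $e_1,e_2$ be non-resonant edges at a target with point $P'$ and prime $p\in\cP$. Then $\xi^i_p(P_{e_1},P')$ and $\xi_p^i(P_{e_2},P')$ are independent and uniform for $i=1,2$. So $X^1_{e_1}-X^2_{e_1}$ and $X^1_{e_2}-X^2_{e_2}$ are orthogonal, and Lemma~\ref{lem:pairs} gives $\Ex\|\Psi^1-\Psi^2\|_2^2\ll\Delta N_*$.

By Cauchy--Schwarz and the bound $\phi(o)d(o)\leq K\Delta$,
\[
|\phi(o)\Psi^i(o)-\widetilde\Psi^i(o)|^2\leq K\Delta\sum_{e\ni o,\ s_e\in\cV}(1-\phi_e)X_e.
\]
With \eqref{eq:loss} this yields
\begin{equation}\label{eq:ghost}
\Ex\|\widetilde\Psi^1-\widetilde\Psi^2\|_2^2\ll\Delta^2N_*/K^2.
\end{equation}

\emph{Step 3: symmetrization.} We have
\begin{equation}\label{eq:form}
\|\widetilde\Psi^0-\widetilde\Psi^2\|_2^2-\|\widetilde\Psi^1-\widetilde\Psi^2\|_2^2=\langle\bM f,f\rangle,\qquad\bM=\sum_{p\in\cP}\bM_p,
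\end{equation}
where $\bM_p$ is the Hermitian matrix on sources with entries
\begin{multline*}
\bM_p(s_1,s_2)=\sum\phi(o)^2\phi_{e_1}\phi_{e_2}\overline{\omega_{e_1}}\omega_{e_2}\\
\times\Big[(X^0_{e_1}-X^2_{e_1})(X^0_{e_2}-X^2_{e_2})-(X^1_{e_1}-X^2_{e_1})(X^1_{e_2}-X^2_{e_2})\Big].
\end{multline*}
The sum is over the targets $o$ with prime $p$ which are joined to $s_1,s_2$ by links $e_1,e_2$. The damping factors give the following bounds, both for the actual graph and in the model:
\begin{equation}\label{eq:rows}
\sum_p\sum_{s_2}|\bM_p(s_1,s_2)|\leq2K^4\Delta^2,\qquad\sum_{s_2}|\bM_p(s_1,s_2)|\leq2K^4\Delta.
\end{equation}

Now work in the model at a seed $s$ which is a source, and fix $p\in\cP$. Let $\Theta'$ be the symmetric form modulo $Q$ which is congruent to $\xi_p^1$ modulo $p$ and to $0$ modulo $Q/p$. The map
\[
(\Theta,\xi_p^1,\xi_p^2)\longmapsto(\Theta+\Theta',\,-\xi_p^1,\,\xi_p^2-\xi_p^1)
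\]
preserves the probability measure. It adds $\Theta'(P,P')/S$ to $\theta_e$. Since no source label contains $p$, this number is an integer. It is divisible by $c$, and also by $p_e$ if $p_e\neq p$. Hence all $\omega_e$ are unchanged, and so are all $X_e^i$ with $p_e\neq p$.

If $p_e=p$, then $Sm_e$ increases by $\xi^1_p(P,P')$ modulo $p$. By \eqref{eq:X}, the map exchanges $X_e^0$ with $X_e^1$ and fixes $X_e^2$. In particular all damping factors are unchanged. The map therefore changes the sign of $\bM_p$ and fixes every other summand of $\bM$.

It follows that $(\bM_{p_1}\cdots\bM_{p_\ell})(s,s)$ has expectation zero in the model if some prime occurs exactly once among the $p_j$. The other sequences contain at most $\ell/2$ distinct primes and fall into at most $\ell^\ell$ patterns of equalities. For each pattern, use the first bound in \eqref{eq:rows} at the first occurrence of a prime and the second bound at later occurrences. The expectation of $\bM^\ell(s,s)$ in the model is thus at most
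\[
(2\ell K^4\Delta^{3/2})^\ell\leq(\Delta^2/K^2)^\ell
\]
in modulus. Moreover $\bM^\ell(s,s)$ is a sum of at most $(8W^2)^\ell\leq M^{1/10}$ monomials. Lemma~\ref{lem:transfer} gives, for the actual graph,
\begin{equation}\label{eq:trace}
\Ex\sum_{\text{sources }s\in\cV}\bM^\ell(s,s)\ll(\Delta^2/K^2)^\ell N_*.
\end{equation}

\emph{Step 4: conclusion.} By \eqref{eq:rows} the operator $\bM$ is bounded. As $\ell$ is even, $\bM^\ell$ is positive semidefinite, so
\[
2|\bM^\ell(s_1,s_2)|\leq\bM^\ell(s_1,s_1)+\bM^\ell(s_2,s_2).
\]
Each row of $\bM^\ell$ has at most $W$ non-zero entries, and $|f|\leq1_\cV$. Hence $\langle\bM^\ell f,f\rangle\leq W\sum_{s\in\cV}\bM^\ell(s,s)$. The spectral theorem, H\"older's inequality and \eqref{eq:trace} give
\[
\Ex|\langle\bM f,f\rangle|\leq\|f\|_2^{2-2/\ell}\big(\Ex\langle\bM^\ell f,f\rangle\big)^{1/\ell}\ll W^{1/\ell}\Delta^2N_*/K^2\ll\Delta^2N_*/K^2.
\]
By \eqref{eq:ghost} and \eqref{eq:form}, the same bound holds for $\Ex\|\widetilde\Psi^0-\widetilde\Psi^2\|_2^2$. This function is supported in $\cV$, so Cauchy--Schwarz and \eqref{eq:L1} give \eqref{eq:goal}.
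\end{proof}

\section{Deriving mean square estimates}\label{sec:ms}

We use three standard facts about Dirichlet polynomials.
\begin{itemize}
\item[(D1)] Let $|c_p|\leq1$ and $B\geq1$. The number of $1$-spaced points $t\in[-X,X]$ with $|\sum_{P\leq p\leq2P}c_pp^{-1-it}|\geq1/B$ is
\[
\ll B^2X^{2(\log B+\log\log X)/\log P}
\]
(see \cite[Lemma 8]{MR}).
\item[(D2)] If $I\subset[z,N]$ is an interval and $|t|\leq N^2$, then for every fixed $B$,
\[
\sum_{v\in I\text{ prime}}v^{-1+it}\ll\frac L{1+|t|}+L^{-B}.
\]
This follows from the Vinogradov--Korobov zero-free region \cite[Lemma 2]{MR2}.
\item[(D3)] Let $U\geq\sqrt N$ and $|c_u|\leq1$. If $\mathcal T$ has diameter at most $N^{1.01}$ and is covered by $N^{0.01}$ unit intervals, then
\[
\int_{\mathcal T}\Big|\sum_{U\leq u\leq2U}c_uu^{-1+it}\Big|^2dt\ll1.
\]
This follows by the Hal\'asz--Montgomery duality argument \cite[Chapter 9]{IK} from $\sum_ue^{-u/U}u^{it}\ll Ue^{-|t|}+U^{1/2}(1+|t|)^{1/5}$, a consequence of $\zeta(\frac12+it)\ll(1+|t|)^{1/5}$.
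\end{itemize}

\begin{Proposition}\label{prop:II}
Let $A\geq1$, $k=\lceil1400A\rceil$ and $A'=33(2A+4)$, and let $E$ be large in terms of $A$. Let $a=a_1*a_2$ be bilinear. Suppose that $a_2$ is the indicator of the primes in an interval and that all partial sums of $a_1$ are $O(UL^{-A'})$. Then $\|Ta\|_2^2\ll NRL^{-A}$.
\end{Proposition}

\begin{proof}
By Proposition~\ref{prop:core} it suffices to bound $\mathcal S(a)$. For a function $f$ on $(0,\infty)$ put
\[
\mathcal Hf(x)=\sum_{p,p'\in\cQ_0}\frac{\overline{\gamma(p)}\gamma(p')}pf(xp'/p).
\]
Writing $m(n)=cr$ in the definition of $\mathcal S(a)$, we find
\[
\mathcal S(a)=\sum_{c,c'}\gamma(c)\overline{\gamma(c')}\sum_{r\in\N}a^\sharp(cr)\overline{\mathcal Ha^\sharp(c'r)}\ll\frac{LR}{C_0}N^{1/2}\|\mathcal Ha^\sharp\|_{\ell^2(\N)}.
\]
Here we used $|a^\sharp|\ll L$, Cauchy--Schwarz and the analogue of \eqref{eq:lcm} for the numbers $c'$. With $\delta=L^{-2A-4}$, it is enough to prove
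\begin{equation}\label{eq:H}
\|\mathcal Ha^\sharp\|_{\ell^2(\N)}^2\ll C_0^2NL^2\delta.
\end{equation}

Let $\psi:\R\to[0,1]$ be smooth, with $\psi^{(j)}\ll\delta^{-j}$, and equal to $1_{[0,1)}$ outside the $\delta$-neighbourhoods of $0$ and $1$. Put $f(x)=\sum_na(n)\psi(\alpha n+\beta-x)$. For fixed $p,p'$, Lemma~\ref{lem:equi} with $\theta=\alpha p/p'$ shows that $f(mp'/p)\neq a^\sharp(mp'/p)$ for only $O(\delta N)$ integers $m$. So we may replace $a^\sharp$ by $f$ in \eqref{eq:H}.

Both $f$ and $\mathcal Hf$ are supported where $x\asymp X:=UV$. Let
\[
\hat f(t)=\int_0^\infty f(x)x^{-1/2+it}dx,\qquad\Gamma(t)=\sum_{p\in\cQ_0}\gamma(p)p^{-1/2-it}.
\]
Then $\widehat{\mathcal Hf}=|\Gamma|^2\hat f$ and $|\Gamma|^2\leq C_0$. The Sobolev inequality on unit intervals and Plancherel's theorem give
\begin{equation}\label{eq:mellin}
\|\mathcal Hf\|^2_{\ell^2(\N)}\ll\int\big(|\mathcal Hf|^2+|(\mathcal Hf)'|^2\big)dx\ll\int\Big(1+\frac{|t|}X\Big)^2|\Gamma(t)|^4|\hat f(t)|^2dt.
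\end{equation}
Plancherel's theorem also gives $\int(1+|t|/X)^4|\hat f|^2dt\ll XL^2\delta^{-4}$. Put $\epsilon=\delta^3$ and
\[
\mathcal T=\{t:|t|\leq X/\epsilon,\ |\Gamma(t)|^2\geq\epsilon C_0\}.
\]
The complement of $\mathcal T$ contributes $O(C_0^2\epsilon^2XL^2\delta^{-4})$ to \eqref{eq:mellin}, which is acceptable. By (D1), the set $\mathcal T$ is covered by $N^{0.01}$ unit intervals once $E$ is large.

For $t\in\mathcal T$ we use
\[
\hat f(t)=\int\psi(\zeta)\sum_na(n)(\alpha n+\beta-\zeta)^{-1/2+it}d\zeta.
\]
For $X\leq n\leq4X$, the last power equals $X^{1/2}n^{-1+it}\chi(\log(n/X))$, where $\chi=\chi_{t,\zeta}$ can be taken smooth, supported in $[-1,2]$, and such that $\chi^{(j)}\ll\epsilon^{-j}$. Fourier inversion for $\chi$ gives
\[
|\hat f(t)|\ll X^{1/2}\epsilon^{-2}\int|(\mathcal D_1\mathcal D_2)(t+t')|\frac{dt'}{1+t'^2},\qquad\mathcal D_j(t)=\sum_na_j(n)n^{-1+it}.
\]
The range $|t'|>N$ is harmless, since $|\mathcal D_j|\ll1$. So the contribution of $\mathcal T$ to \eqref{eq:mellin} is $O(C_0^2X\epsilon)$, as required, provided that
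\[
\int_{\mathcal T+t'}|\mathcal D_1\mathcal D_2|^2dt\ll\epsilon^7\qquad(|t'|\leq N).
\]
By (D2) and (D3), the part with $|t|\geq\epsilon^{-5}$ is $O(L^2\epsilon^{10})$. For $|t|<\epsilon^{-5}$, partial summation gives $\mathcal D_1(t)\ll\epsilon^{-5}L^{-A'}=\epsilon^6$, so this part is $O(\epsilon^7)$.
\end{proof}

\begin{Proposition}\label{prop:I}
Let $A,k\geq1$ and let $E$ be large in terms of $A$. Let
\[
a(n)=\sum_{d\leq\sqrt N/z}\varrho_d\,1_{I_d}(n)\Big(1_{d\mid n}-\frac1d\Big),
\]
where $|\varrho_d|\leq1$ and the $I_d\subset[\sqrt N,4N]$ are intervals. Then $\|Ta\|_2^2\ll NRL^{-A}$.
\end{Proposition}

\begin{proof}
At the cost of a factor $L^2$ we may assume that $D\leq d<2D$. Then $|a|\ll\tau$, the divisor function. By \eqref{eq:lcm}, the sum of $\tau(n)^4+\tau(n')^4$ over the non-zero terms of \eqref{eq:square} is
\[
\ll R\sum_{n\leq4N}\tau(n)^4\nu(m(n))\ll NRL^{128}.
\]
By Cauchy--Schwarz and Lemma~\ref{lem:deg}, the terms with $\gcd(b,b')>1$ or $t=0$ contribute $O(NRL^{64-E/2})$.

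Fix coprime $b,b'$ and $0<|t|\leq\kappa R$. Then $(n,n')=(n_t+jb,n'_t+jb')$ with $j\in\Z$. The two indicator conditions in \eqref{eq:square} say that $\alpha j\bmod1$ lies in an arc of length
\[
\eta(t)=\frac1b\,\Big|\Big\{x\in[0,1):0\leq\frac{b'}b(x-\beta)+\beta-\frac{\alpha t}b<1\Big\}\Big|.
\]
As a function of a real variable, $\eta$ is unimodal and $O(1/R)$.

Expand $a(n)\overline{a(n')}$ as a sum over $d,d'$. The conditions $n\in I_d$ and $n'\in I_{d'}$ confine $j$ to an interval of length $\Lambda+O(1)$, where $\Lambda\ll N/R$ does not depend on $t$. Also
\[
\Big(1_{d\mid n}-\frac1d\Big)\Big(1_{d'\mid n'}-\frac1{d'}\Big)=\sum\pm\frac{d_1d_2}{dd'}1_{d_1\mid n}1_{d_2\mid n'},
\]
where $(d_1,d_2)$ runs through $(d,d'),(d,1),(1,d'),(1,1)$ with signs $+,-,-,+$. Put $r=\gcd(b'd_1,bd_2)$. The conditions $d_1\mid n$ and $d_2\mid n'$ are soluble exactly when $r\mid t$, and they then define one class of $j$ modulo $d_1d_2/r$. In this case $r\ll R$.

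Suppose that $\|h\alpha d_1d_2\|\geq z^{-1/2}$ for $1\leq h\leq G$ and all four pairs $(d_1,d_2)$. Since $N/(d_1d_2)\geq z^2$, the Erd\H{o}s--Tur\'an inequality shows that the number of $j$ meeting all the conditions is
\[
1_{r\mid t}\,\eta(t)\frac{\Lambda r}{d_1d_2},
\]
up to a negligible multiple of $N/(d_1d_2)$. By \eqref{eq:adm}, the supposition holds for all $(d,d')$ if $2D<Y^{1/4}$. Otherwise it holds for all but a negligible proportion of them, by Lemma~\ref{lem:bad}. For the exceptions the formula holds with error $O(N/(d_1d_2))$. The total error is therefore a negligible multiple of $N$.

Now $\sum_{t\neq0,\,r\mid t}r\eta(t)=\int\eta+O(r/R)$, and the four integrals cancel. Each $r$ divides $\gcd(b'd,bd')$. What remains is
\[
\ll\frac N{R^2D^2}\sum_{b,b',d,d'}\gcd(b'd,bd')\leq\frac N{R^2D^2}\sum_{x,x'\ll RD}\tau(x)\tau(x')\gcd(x,x')\ll NL^6.
\]
As $R\geq L^E$, this is acceptable.
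\end{proof}

\section{Proving Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}\label{sec:proofs}

Take $k$ and $A'$ from Proposition~\ref{prop:II} with $A=130$. Fix $E$ so large that this proposition applies, and that Proposition~\ref{prop:I} applies with the exponent $2A'+130$. Thus $k$ and $E$ are absolute constants. Let $\cB$ be any $(k,E)$-family.

For a sequence $f$, let $f^\circ$ be obtained by averaging $f$ over the integers in each interval
\[
\big(N(1+L^{-110})^j,\ N(1+L^{-110})^{j+1}\big],\qquad j\in\Z.
\]
Let $\rho$ be the indicator of the integers with no prime factor below $z$, and let $\rho_v$ be the indicator of those with no prime factor in $[z,v)$. For a sequence $\vartheta$ with $|\vartheta|\leq1$ put
\[
f_\vartheta(n)=1_{(\sqrt N,N]}(n)\sum_{\substack{uv=n,\ v\text{ prime}\\ z\leq v\leq\sqrt N/z}}\vartheta(u)\rho_v(u).
\]
This sum has at most one non-zero term.

\begin{Lemma}\label{lem:dec}
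If $f=f_\vartheta$ or $f=\rho1_{(\sqrt N,N]}$, then $\|T(f-f^\circ)\|_1\ll NL^{-10}$.
\end{Lemma}

\begin{proof}
Call a sequence $r$ supported in $[1,O(N)]$ \emph{small} if $\|r\|_1\ll NL^{-40}$ and $\|r\|_2^2\ll NL^5$. Then $r^\circ$ is small as well, and $\|Tr\|_1\ll NL^{-10}$ by \eqref{eq:triv}, \eqref{eq:lcm} and H\"older's inequality.

We claim that $f=a+\sigma+r$, where $r$ and $\sigma-\sigma^\circ$ are small, $|\sigma|\ll L$, and $a$ is a sum of $O(L^{52})$ sequences as in Proposition~\ref{prop:II} and $O(L^{A'+52})$ sequences as in Proposition~\ref{prop:I}. All these sequences will be supported in $[\sqrt N,4N]$.

Grant the claim. The two propositions and Cauchy--Schwarz give $\|Ta\|_1\ll NL^{-13}$. All partial sums of $a$ are $O(NL^{52-A'})$, and there are $O(L^{111})$ averaging intervals. Since also $\|a\|_2^2\ll NL^5$, the sequence $a^\circ$ is small. Hence $f-f^\circ-a$ is small, and the lemma follows.

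For $f=\rho1_{(\sqrt N,N]}$, the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} gives $|\varrho_d|\leq1$, $d\leq N^{1/4}$, such that $|\rho(n)-\sum_{d\mid n}\varrho_d|$ has negligible mean over $n\leq N$. This proves the claim, with $\sigma=(\sum\varrho_d/d)1_{(\sqrt N,N]}$.

For $f=f_\vartheta$, cut the range of $v$ into $O(L^{51})$ intervals $I\subset[V,V(1+L^{-50})]$, where $V$ is the left endpoint of $I$. For $v\in I$ replace
\[
\vartheta(u)\rho_v(u)1_{\sqrt N<uv\leq N}\qquad\text{by}\qquad\vartheta(u)\rho_V(u)1_{N/z\leq uV\leq N}.
\]
This affects only the pairs for which $uv\leq2N/z$, or $N<uv\leq N(1+L^{-50})$, or $u$ has a prime factor in $I$. There are $O(NL^{-49})$ such pairs in all, so the error is small. Splitting the range of $u$ dyadically, we obtain $O(L^{52})$ bilinear sequences $a_1*a_2$ in which $a_2$ is the indicator of the primes in $I$.

For each of these, divide $[U,2U)$ into $\lceil L^{A'}\rceil$ equal intervals. Let $a_1'$ be the step function which equals, on each of them, the mean of $a_1$ over its integers. Then $\frac12(a_1-a_1')*a_2$ is as in Proposition~\ref{prop:II}. Put
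\[
\sigma_1(n)=\sum_{v\in I\text{ prime}}\frac{a_1'(n/v)}v.
\]
Then $a_1'*a_2-\sigma_1$ is a sum of $\lceil L^{A'}\rceil$ sequences as in Proposition~\ref{prop:I}.

By the prime number theorem, $\sigma_1(n)$ differs negligibly from $\int_Ia_1'(n/v)\frac{dv}{v\log v}$. As a function of $\log n$, this integral is the convolution of a bounded function with a function of variation $O(1)$, so it has Lipschitz constant $O(1)$. Let $\sigma$ be the sum of all the $\sigma_1$. Then $|\sigma|\leq\sum_v1/v\ll L$ and $|\sigma-\sigma^\circ|\ll L^{-58}$. This proves the claim.
\end{proof}

\begin{Proposition}\label{prop:key}
Let $\mathbb P_N$ be the set of primes up to $N$. Uniformly for $|\Phi|\leq1$,
\[
\sum_w\Phi(w)\,T1_{\mathbb P_N}(w)=\frac1{\alpha L}\sum_{\substack{b\in\cB,\ w\in\N\\ bw\leq\alpha N}}\gamma(b)\Phi(w)+O(NL^{-6/5}).
\]
If $\Phi$ is supported on the primes, the error is $O(NL^{-11/5})$. Moreover $\|T(\lambda1_{[1,N]})\|_1\ll NL^{-1/8}$.
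\end{Proposition}

\begin{proof}
Let $\mathcal E$ be the indicator of the products $uv\leq N$ of two primes with $\sqrt N/z<v\leq u$. Note that
\[
\sum_{\sqrt N/z<v\leq\sqrt N,\ v\text{ prime}}\frac1v\ll L^{-1/4}.
\]
Sorting integers by their least prime factor gives
\[
f:=(1_{\mathbb P_N}+\mathcal E)1_{(\sqrt N,N]}=\rho1_{(\sqrt N,N]}-f_\rho.
\]
So Lemma~\ref{lem:dec} allows us to replace $f$ by $f^\circ$. By the prime number theorem and the Brun--Titchmarsh inequality, $f^\circ=L^{-1}+O(L^{-5/4})$ on $[N/z,N]$. The error here contributes $O(NL^{-5/4})$, or $O(NL^{-9/4})$ if $\Phi$ is supported on primes. The range $n<N/z$ contributes $O(N/z)$. It remains to evaluate $T1_{[1,N]}$ and to bound the contribution of $\mathcal E$.

The number of $n\in\Z$ with $m(n)=m$ is $1/\alpha+\chi(m/\alpha)$, where $\chi$ is a fixed step function of period $1$ and mean zero. By Parseval's identity,
\[
\int_0^1\chi(bx)\chi(b'x)\,dx\ll\frac{\gcd(b,b')^2}{bb'},
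\]
and the right side sums to $O(R)$ over $b,b'\in\cB$. Lemma~\ref{lem:equi} and Koksma's inequality then give
\[
\sum_w\Big|\sum_{b\leq\alpha N/w}\gamma(b)\chi(bw/\alpha)\Big|^2\ll N.
\]
Thus $T1_{[1,N]}(w)$ differs from $\alpha^{-1}\sum_{b\leq\alpha N/w}\gamma(b)$ by $O(NR^{-1/2})$ in $\ell^1$. This gives the main term.

To treat $\mathcal E$, fix $b$ and $v$ and put $U=N/v\geq\sqrt N$. By Lemma~\ref{lem:bad}, the $v$ with $\|h\alpha v\|<z^{-1/2}$ for some $1\leq h\leq G$ form a negligible proportion of each dyadic range, and we discard them. For the other $v$, the sequence $(\alpha uv/b)_{u\leq2U}$ has negligible discrepancy.

Choose integers $1\leq r\leq N^{1/4}$ and $s$ with $|r\alpha v/b-s|\leq N^{-1/4}$. Then $s>r$. Cover $[1,U]$ by disjoint progressions in $[1,2U]$ with difference $r$ and length $B=\lfloor N^{1/8}\rfloor$. If a progression contains some $u_0$ with $m(u_0v)=bw_0$, then all its terms satisfy $\|(\alpha uv+\beta)/b\|\leq2/b$. There are therefore $O(U/(bB))$ such progressions.

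On each of them, $m((u_0+jr)v)=bw$ forces $w=w_0+js$. By the upper bound sieve, $u_0+jr$ is prime for $O(BL^{-1}\log L)$ values $|j|\leq B$, and $u_0+jr$ and $w_0+js$ are both prime for $O(BL^{-2}\log^2L)$ of them. (If the two forms are proportional, the latter happens $O(1)$ times.) Summing over $b$ and $v$, we find that $\mathcal E$ contributes $O(NL^{-5/4}\log L)$ in general and $O(NL^{-9/4}\log^2L)$ if $\Phi$ is supported on primes.

Finally, $\lambda1_{[1,N]}+f_\lambda$ vanishes except at $n\leq\sqrt N$ and at those $n\leq N$ which have no prime factor in $[z,\sqrt N/z]$. There are $O(NL^{-1/4})$ such $n$. Also $(\lambda1_{[1,N]})^\circ$ is negligible on $[N/z,N]$, by the prime number theorem. The last assertion now follows from Lemma~\ref{lem:dec}, \eqref{eq:triv}, \eqref{eq:lcm} and Cauchy--Schwarz.
\end{proof}

We next combine many families. Fix $\Lambda\geq2$ and put $j_i=\lceil Ee^{\Lambda i}\log L/\log2\rceil$. For $0\leq i\leq k$ let $\mathcal R_i$ be the set of primes in $[2^{j_i},2^{j_{i+1}})$, so that $\sum_{q\in\mathcal R_i}1/q\to\Lambda$. The set
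\[
\cB^*=\{q_0\cdots q_k:q_i\in\mathcal R_i\}
\]
consists of polylogarithmic numbers. It is a disjoint union of $O((\log L)^{k+1})$ sets, each a $(k,E)$-family.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\mathcal W(m)=\Lambda^{-k-1}|\{b\in\cB^*:b\mid m\}|$. By Lemma~\ref{lem:equi}, a polylogarithmic $d$ divides $m(p)$ for a proportion $1/d$ of the primes $p\leq N$, up to a negligible error. Hence $\mathcal W(m(p))$ has mean $1+o(1)$ and second moment at most $(1+1/\Lambda)^{k+1}+o(1)$. The same holds for $\mathcal W(m)$ with $m\leq\alpha N$, and for $\mathcal W(m(n))$ with $n\leq N$. We may therefore insert the weight $\mathcal W$ into each average in \eqref{eq:B1} and \eqref{eq:B2}, with an error $O(\Lambda^{-1/2})+o(1)$. The constant in the first term is absolute.

By (B), all primes in the sets $\mathcal R_i$ are at most $y$ when $N$ is large. Let $\gamma$ agree with $g$ at the primes, and put
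\[
\Phi_1(w)=g(w)\,\Phi\big(w_{>y},\Omega(w)+k+1\big).
\]
For $b\in\cB^*$ coprime to $w$ we have $F(bw)=\gamma(b)\Phi_1(w)$. In the other terms $bw$ is divisible by $bq$ for some prime $q\mid b$, and these terms contribute $o(1)$ to each average.

Apply Proposition~\ref{prop:key} with $\Phi_1$ to each family in $\cB^*$, and sum. This gives \eqref{eq:B1} and \eqref{eq:B2} with the weight $\mathcal W$ inserted. Let $N\to\infty$ and then $\Lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The sufficiency of (B) follows from Theorem~\ref{thm:B}. If (B) fails, then $y\leq L^u$ for some fixed $u\geq1$ and infinitely many $N$. The supremum in the theorem does not increase with $y$, so we may assume that $y=L^u$ for these $N$.

Let $\mathcal A$ be the set of integers $w>NL^{-1/2}$ which are not of the form $m(p)_{>y}$ with $p\leq N$. Consider the products $aw\leq\alpha N$ in which $a\leq L^{1/4}$ and $w>NL^{-1/2}$ has no prime factor up to $y$. By the fundamental lemma, their number is
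\[
\gg\sum_{a\leq L^{1/4}}\frac N{a\log y}\gg\frac Nu.
\]
At most $\pi(N)L^{1/4}=o(N)$ of them have $w\notin\mathcal A$. So, for this $\mathcal A$, the first proportion in the theorem is $0$ and the second is bounded away from $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $\Lambda=2$, so that $\max\cB^*\leq L^C$ with $C$ absolute. Apply Proposition~\ref{prop:key} to each family in $\cB^*$, with $\gamma=1$ and with $\Phi$ the indicator of the primes. The number of triples $(p,b,q)$ with $p\leq N$, $b\in\cB^*$, $q$ prime and $m(p)=bq$ is
\[
\frac1{\alpha L}\sum_{b\in\cB^*}\pi(\alpha N/b)+o(NL^{-2})=(2^{k+1}+o(1))\frac N{L^2}.
\]
Only polylogarithmically many triples have $q\leq L^C$, and each of the others is determined by $p$. This proves the assertion for every large admissible $N$.
\end{proof}

\section{Some open questions}\label{sec:open}

\paragraph{7.1.} Watson's theorem holds for every irrational slope. Our symmetrization relies on the equidistribution of \eqref{eq:entries}, which fails at scales where $\alpha$ is extremely close to a rational number of small height.

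\begin{Question}
Can condition {\rm(A)} be omitted from Theorems~\ref{thm:A} and~\ref{thm:B}?
\end{Question}

\paragraph{7.2.} Linearity was used to ensure that only few nodes are near a given one. We know of no substitute for this property for the non-linear functions treated in \cite{BR}.

\begin{Question}
Let $f$ belong to a Hardy field, with $f(t)/t\to\infty$ and $f(t)=t^{1+o(1)}$; for instance, let $f(t)=t\log t$. Is $\sum_{p\leq N}\mu(\lfloor f(p)\rfloor)=o(\pi(N))$?
\end{Question}

\paragraph{7.3.} The theorem of Bergelson and Richter concerns tuples, whereas our graph handles one integer part at a time.

\begin{Question}
Let $\alpha_1,\dots,\alpha_r>0$ be such that $1,\alpha_1,\dots,\alpha_r$ are linearly independent over $\mathbb Q$. Is $\sum_{p\leq N}\lambda(\lfloor\alpha_1p\rfloor)\cdots\lambda(\lfloor\alpha_rp\rfloor)=o(\pi(N))$?
\end{Question}

\end{document}
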